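# A proof of Harborth's conjecture, for the independent odd crossing number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the crossing number and the independent odd crossing number of every complete multipartite graph. Both equal the number conjectured by Harborth in 1971. This contains the recent theorems of Schaefer and Štefankovič on $K_n$ and $K_{m,n}$ and answers their first open question.

## 1. Introduction

The *independent odd crossing number* $\operatorname{iocr}(G)$ is the minimum, over plane drawings of $G$, of the number of pairs of independent edges that cross an odd number of times. Clearly $\operatorname{iocr}\le\operatorname{cr}$.

Let $G=K_{n_1,\dots,n_k}$ with $k\ge2$. Put $n=\sum n_i$, $d_i=n-n_i$, $\varepsilon_i=n_i\bmod 2$, $\nu=\sum\varepsilon_i$ and $X(j)=\lfloor j/2\rfloor\lfloor (j-1)/2\rfloor$. Harborth [5] (see [3, Theorem 2.1]) proved that $\operatorname{cr}(G)\le Z(G)$, where

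$$
\begin{aligned}
Z(G)={}&\frac18\Bigg(3\sum_{h<i<j<l}n_hn_in_jn_l+3\binom{\lfloor\nu/2\rfloor}{2}-\sum_{i<j}n_in_j\Big\lfloor\frac{\nu-\varepsilon_i-\varepsilon_j}{2}\Big\rfloor\Bigg)\\
&+\sum_iX(n_i)X(d_i)-\sum_{i<j}X(n_i)X(n_j).
\end{aligned}
$$

He conjectured equality. The Harary–Hill and Zarankiewicz conjectures are special cases.

**Previous results.** OpenAI [8] proved these two special cases. Balko [1] extended the first to the variant $\operatorname{ocr}_+$, and obtained consequences for complete graphs minus an edge or a perfect matching. Schaefer and Štefankovič [10] proved $\operatorname{iocr}=Z$ for complete and complete bipartite graphs. They posed Harborth's conjecture as an open question, starting with $k=3$.

Other known cases have all parts but one small [3], or reduce to the bipartite case, as $K_{1,m,n}$ does [6, 12]. For $K_{n,n,n}$ and large $n$, Gethner et al. [4] proved the lower bound $0.666\,Z$, and $0.973\,Z$ for straight-line drawings.

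**Theorem 1.** *For every complete multipartite graph $G$,*
$$\operatorname{iocr}(G)=\operatorname{cr}(G)=Z(G).$$

This also determines the odd, pair and algebraic crossing numbers, which lie between $\operatorname{iocr}$ and $\operatorname{cr}$. Two special cases are worth stating.

* For three parts, summing over $i$ with $\{j,l\}=\{1,2,3\}\setminus\{i\}$,
$$\operatorname{cr}(K_{n_1,n_2,n_3})=\sum_i\Big(X(n_j)X(n_l)+X(n_i)\lfloor n_jn_l/2\rfloor\Big).$$
Straight-line drawings attain this value [4], so it is also the rectilinear crossing number. This proves both tripartite conjectures of [4].
* Deleting a matching of size $t$ lowers $\operatorname{cr}(K_{2r})$ by exactly $t\binom{r-1}2$, as Mohar [7] conjectured. It lowers $\operatorname{cr}(K_{2r+1})$ by exactly $t\binom r2-\binom t2$.

**Method.** We use the polynomial framework of [8] in the characteristic-two form of [10]. Those proofs show that a polynomial vanishing on all crossing pairs also vanishes on adjacent pairs. They then divide it by a fixed polynomial that expresses adjacency. For general multipartite graphs this divisibility is not available.

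We instead represent the vertices by lines in $k$ directions and restrict to pairs of points collinear with the origin. On this hypersurface the diagonal is a divisor, and we prove by descent that a residue pairing is nondegenerate (Section 3). Sections 4–6 turn this into the exact count.

Differentiating sums of squares in characteristic two is an idea from [10], and earlier from Papadakis and Petrotou [9]. Our polynomial spaces are planar cases of those in zonotopal algebra [2]. The proof of Theorem 1 uses only two outside results: Harborth's upper bound and the classical fact quoted in Lemma 2.

## 2. Setup

Let $V_1,\dots,V_k$ be the parts, $V$ the vertex set, $E$ the edge set, $m=|E|$, and $E_v$ the set of edges at $v$. A quantity indexed by a part is also indexed by the vertices of that part; thus $d_v$ is the degree of $v$.

Fix a drawing of $G$. Let $T$ be the set of *ordered* pairs of independent edges that cross oddly. We must prove $|T|\ge2Z(G)$.

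**Lemma 2.** *There is an $\mathbb F_2$-valued function on $E\times E$ of the form*
$$R(e,f)=\sum_{v\in e}R_1(v,f)+\sum_{w\in f}R_2(e,w)$$
*that is the indicator of $T$ on independent pairs, and satisfies $R(e,f)+R(f,e)=1$ for distinct adjacent $e,f$.*

*Proof.* Order the vertices and put $R_0(e,f)=\#\{(v,w)\in e\times f:v<w\}\bmod 2$. For independent edges this is the crossing parity in the convex drawing. By the classical theorem of van Kampen and Tutte [11], the crossing parities of independent edges in any two drawings differ by edge–vertex switches. That is, for some $R':V\times E\to\mathbb F_2$, the parities in our drawing are
$$R_0(e,f)+\sum_{v\in e}R'(v,f)+\sum_{w\in f}R'(w,e).$$
Define $R$ by this formula on all pairs. For distinct adjacent edges, $R(e,f)+R(f,e)$ counts the three pairs $(v,w)\in e\times f$ with $v\ne w$. ∎

### Lines and weights

We work over the rational function field $\mathbb F=\mathbb F_2(s_1,\dots,s_k,(c_v)_{v\in V})$. In the plane with coordinates $(x,u)$, put $\xi_i=u+s_ix$. For $v\in V_i$, let $C_v$ be the line $\ell_v=0$, where $\ell_v=\xi_i+c_v$.

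An edge $e=vw$ corresponds to the *node* $p_e=C_v\cap C_w$, namely
$$p_e=\frac{c_w(1,s_v)+c_v(1,s_w)}{s_v+s_w}=(x_e,\ t_ex_e),\qquad x_e=\frac{c_v+c_w}{s_v+s_w}.\tag{1}$$
No third line passes through $p_e$. Among the $c$'s, the slope $t_e$ depends on exactly $c_v$ and $c_w$. Hence the $t_e$ differ from each other and from all $s_i$.

Put
$$\omega_e^{-1}=(s_v+s_w)\prod_{v'\ne v,w}\ell_{v'}(p_e).$$
For $v\in V_i$ and $e\in E_v$, restricting the linear factors to $C_v$ gives
$$\omega_e=\frac{\zeta_v}{\prod_{f\in E_v\setminus e}(x_e+x_f)},\qquad \zeta_v^{-1}=\prod_{w\in V_i\setminus v}(c_v+c_w)\prod_{w\notin V_i}(s_i+s_w).$$
By Lagrange interpolation,
$$\sum_{e\in E_v}\omega_eg(x_e)=\zeta_v\,[x^{d_v-1}]g\qquad\text{if }\deg g\le d_v-1.\tag{2}$$

Derivations of $\mathbb F$ kill squares. Differentiating with respect to $c_w$, for each neighbour $w$ of $v$, shows that for $y\in\mathbb F^{E_v}$,
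$$\sum_{e\in E_v}x_ey_e^2=0\ \Longrightarrow\ y=0.\tag{3}$$

### Polynomial spaces

For $g\in\mathbb F[x,u]$, let $\deg_ig$ be its degree in $x$ when written in the coordinates $(x,\xi_i)$. For an integer vector $a$ with all $a_i\ge-1$, put
$$\mathcal P(a)=\{g:\deg_ig\le a_i\text{ for all }i\}.$$

This space is graded by total degree. Its piece of degree $M$ consists of the forms divisible by $\prod_i\xi_i^{(M-a_i)_+}$. That piece has dimension $\pi(M)_+$, where
$$\pi(M)=M+1-\sum_i(M-a_i)_+.$$
The function $\pi$ is concave and $\pi(-1)=0$. So the nonzero pieces occupy an initial interval of degrees. Moreover, if $N\ge\max a_i$ and $\pi(N)\ge0$, then
$$\dim\mathcal P(a)_{\le N}=\binom{N+2}2-\sum_i\binom{N-a_i+1}2.\tag{4}$$

**Lemma 3.** *The products $\prod_{v\notin e}\ell_v$, for $e\in E$, form a basis of $\mathcal P(d-1)$. Evaluation at the nodes is an isomorphism $\mathcal P(d-1)\to\mathbb F^E$.*

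*Proof.* Here $\pi(n-1)=0$, so (4) with $N=n-2$ gives dimension $m$. The product indexed by $e$ lies in the space, and $p_e$ is the only node where it is nonzero. ∎

We regard elements of $\mathcal P(a)\otimes\mathcal P(b)$ as polynomials $P(p,q)$ in two points. We write $P(e,f)=P(p_e,p_f)$ and $P^*(p,q)=P(q,p)$. We write $P_v(x,x')$ for the restriction of $P$ to $C_v\times C_v$, in terms of the two abscissas. Lemma 2 and (2) give
$$\sum_{e,f\in E}R(e,f)\,\omega_e\omega_fH(e,f)=0\qquad\text{for }H\in\mathcal P(d-2)^{\otimes2}.\tag{5}$$

### The form at a vertex

Define
$$L_v(g)=\sum_{e,f\in E_v,\ e\ne f}R(e,f)\,\omega_e\omega_f\,g(x_e,x_f).$$
If $\deg_xg+\deg_{x'}g\le d_v-3$, then
$$L_v\big((x+x')gg^*\big)=\sum_{e\in E_v}x_e\big(\omega_eg(x_e,x_e)\big)^2.\tag{6}$$
Indeed, by Lemma 2 the left side equals $\sum_{e\ne f}\omega_e\omega_fx_e\,(gg^*)(x_e,x_f)$. The same sum over all $e,f\in E_v$ is zero by (2).

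The next lemma is a version of the local detector of [10]. We include a short proof.

**Lemma 4.** *Let $2j\le d_v-3$, and let $\mathcal Q$ be the space of polynomials of degree at most $j$ in each of $x,x'$. If $g\in\mathcal Q$ and $L_v((x+x')gh)=0$ for all $h\in\mathcal Q$, then $g=0$.*

*Proof.* Take $h=g^*$. By (6) and (3), $g(x,x)$ vanishes at all $x_e$ with $e\in E_v$, so $g=(x+x')g_1$. Taking $h=x'g_1$ then gives $L_v(x'g^2)=0$.

Write $F=\prod_{e\in E_v}(x+x_e)=\sum_iF_ix^i$. At a root of $F$ we have $F'=\sum F_{2i+1}x^{2i}$ and $xF'=\sum F_{2l}x^{2l}$. Since $\omega_e=\omega_e^2F'(x_e)/\zeta_v$,
$$0=\zeta_v^2L_v(x'g^2)=\sum_{i,l}F_{2i+1}F_{2l}\,L_v(g\,x^ix'^{\,l})^2 .$$

The $x_e$ can replace the variables $c_w$ of the neighbours of $v$ as free generators of $\mathbb F$. The Jacobian of $F_0,\dots,F_{d_v-1}$ with respect to them is a nonzero Vandermonde determinant. So $\mathbb F$ has derivations dual to these coefficients, and distinct squarefree monomials in them are linearly independent over the subfield of squares.

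Hence $L_v((x+x')g_1h)=0$ for all $h\in\mathcal Q$. Thus $g_1$ satisfies the hypothesis too, and induction on the degree finishes the proof. ∎

## 3. The vanishing theorem

Put
$$b_i=\lfloor(d_i-1)/2\rfloor,\qquad W=\mathcal P(b),$$
and let $N_W$ be the top degree of $W$. For $W$ we have $\pi(\lfloor n/2\rfloor)\le0$, so $N_W\le\lfloor n/2\rfloor-1$. For odd $n$ equality holds, because $\pi((n-3)/2)=k-(\nu+1)/2>0$.

Call a polynomial $P(p,q)$ **null** if it vanishes on $T$ and $P_v=0$ for every $v$. In this section we show that $W\otimes W$ contains no nonzero null polynomial.

### A residue functional

Let $\Delta(p,q)=\det(p,q)$. Put
$$\bar P(\lambda,\mu,t)=P\big((\lambda,\lambda t),(\mu,\mu t)\big),$$
so that $\bar P=0$ exactly when $\Delta$ divides $P$. We work in $\mathcal L=\mathbb F[\lambda^{\pm1},\mu^{\pm1},t]$, where $*$ exchanges $\lambda$ and $\mu$. Put
$$\kappa=\lambda+\mu,\qquad\delta=\kappa/\mu,\qquad\tau_i=t+s_i,$$
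$$J=\prod_v(\lambda\tau_v+c_v)(\mu\tau_v+c_v),\qquad\mathfrak d=\partial_\lambda\partial_\mu\partial_t .$$

For $v\notin f$, the point
$$z_{v,f}=\Big(\frac{c_v}{t_f+s_v},\ x_f,\ t_f\Big)$$
is a zero of exactly three factors of $J$: the $\lambda$-factor of $v$ and the $\mu$-factors of the two ends of $f$. Differentiating, with $p$ the point of $C_v$ of slope $t_f$, we get
$$\mathfrak dJ(z_{v,f})=x_f(t_f+s_v)\,\omega_f^{-1}\prod_{w\ne v}\ell_w(p)\ne0.\tag{7}$$

Let $\Omega$ be the list of all points $z_{v,f}$ with $R_1(v,f)=1$ and all points $z_{v,f}^*$ with $R_2(f,v)=1$. Define
$$\Pi(\varphi)=\sum_{z\in\Omega}\frac{\varphi(z)}{\mathfrak dJ(z)}\qquad(\varphi\in\mathcal L).$$

**Lemma 5.** *Suppose $H\in\mathcal P(d-1)^{\otimes2}$ and $(x+x')^2$ divides every $H_v$. Then*
$$\Pi(\bar H)=\sum_{e\ne f}R(e,f)\,\omega_e\omega_f\frac{H(e,f)}{\Delta(e,f)}.$$

*Proof.* Expand $R$ as in Lemma 2. The coefficient of $R_1(v,f)$ on the right is
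$$\omega_f\sum_{e\in E_v\setminus f}\omega_e\frac{H(e,f)}{\Delta(e,f)}.$$

If $v\in f$, then $\Delta(\cdot,p_f)=c_v(x+x_f)$ on $C_v$. The quotient is therefore a polynomial of degree at most $d_v-2$ that vanishes at $x_f$. The sum is zero by (2).

If $v\notin f$, then $\Delta(\cdot,p_f)=x_f(t_f+s_v)(x+\lambda_0)$ on $C_v$, where $\lambda_0=c_v/(t_f+s_v)$. For $\deg g\le d_v-1$, partial fractions give
$$\sum_{e\in E_v}\frac{\omega_eg(x_e)}{x_e+\lambda_0}=\frac{g(\lambda_0)}{\prod_{w\ne v}\ell_w(p)}.$$
By (7), the coefficient is $\bar H(z_{v,f})/\mathfrak dJ(z_{v,f})$. The terms with $R_2$ are handled symmetrically. ∎

Let $\theta P$ be obtained from $P$ by applying $x\partial_x+u\partial_u$ in the first point and then setting $q=p$. Then
$$(\theta P)(\lambda,\lambda t)=(\lambda\partial_\lambda\bar P)(\lambda,\lambda,t).\tag{8}$$
So if $P(p,p)\equiv0$ and $\theta P=0$, then $\kappa^2$ divides $\bar P$.

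**Lemma 6.** *Let $P\in\mathcal P(a)\otimes W$, where $a_i+b_i\le d_i-1$ for all $i$. If $P(p,p)\equiv0$ and $\Pi(\bar P\bar P^*)=0$, then $\kappa^2$ divides $\bar P$.*

*Proof.* Write $P_v=(x+x')g_v$. For $e\in E_v$, the value $g_{v,e}=g_v(x_e,x_e)$ is the derivative of $P(\cdot,p_e)$ at $p_e$ in the direction $(1,s_v)$.

Apply Lemma 5 to $PP^*$. The two orders of each independent pair cancel, and (6) evaluates the adjacent pairs:
$$0=\sum_v\sum_{e\in E_v}\frac{x_e}{c_v}(\omega_eg_{v,e})^2.$$
Fix an edge $e=vw$ and apply $\partial^2/\partial c_v\partial c_w$. Only the two terms belonging to $e$ survive, and they give $g_{v,e}/c_v=g_{w,e}/c_w$. By (1),
$$(\theta P)(p_e)=\frac{c_wg_{v,e}+c_vg_{w,e}}{s_v+s_w}=0.$$
Since $\mathcal P(a)$ is graded, $\theta P\in\mathcal P(d-1)$. Lemma 3 gives $\theta P=0$. ∎

### A spanning lemma

Let $\rho$ be a new variable. For $j\ge1$, let $U_j(G)\subset\mathbb F[\rho,t]$ be the span of the polynomials
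$$h(t)\prod_{v\notin S}(\rho\tau_v+c_v),\tag{9}$$
where $S\subset V$, $|S|=2j$, $\deg h\le j-1$, and $h$ is divisible by $\prod_i\tau_i^{\lfloor|S\cap V_i|/2\rfloor}$.

**Lemma 7.** *Let $j\ge1$, $N\ge0$ and $2j+N\le n-1$. Put*
$$o_i=\max\big\{0,\ \ j+N-d_i,\ \ j+\lceil(N-d_i)/2\rceil\big\},\qquad \tau^o=\prod_i\tau_i^{o_i}.$$
*If $g\in\mathbb F[t]$ has degree at most $j+N-1$ and is divisible by $\tau^o$, then $\rho^Ng\in U_j(G)$.*

*Proof.* We fix $N$ and use induction on $j$, allowing empty parts. If only one part is nonempty, its $o_i$ is at least $j+N$, so $g=0$.

For $j=1$, Lemma 3 identifies $U_1$ with $\mathcal P(d-1)$ under $(x,u)=(\rho,\rho t)$. The claim follows because $o_i\ge(N+1-d_i)_+$.

Let $j\ge2$. The definition gives two inclusions:

* $\tau_iU_{j-1}(G')\subset U_j(G)$, if $G'$ arises by deleting two vertices of $V_i$;
* $\mathbb F[t]_{\le1}\,U_{j-1}(G')\subset U_j(G)$, if $G'$ arises by deleting two singleton parts.

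Call part $i$ *big* if $N\ge d_i$. A big part has $n_i\ge2j+1$ and $o_i>0$. Every other part has $o_i\le\lfloor n_i/2\rfloor$.

In passing from $(G,j)$ to $(G',j-1)$, the first deletion changes $o_i$ to $(o_i-1)_+$. In either deletion, the exponent of an untouched part increases by one if the part is big, and is unchanged otherwise. Put $D=j+N-1-\sum_io_i$. We must obtain every $g\in\tau^o\,\mathbb F[t]_{\le D}$.

*Case 1: the set $I$ of big parts is nonempty.* Deleting two vertices of $V_i$, for $i\in I$, yields every $g$ in
$$\tau^o\prod_{l\in I\setminus i}\tau_l\cdot\mathbb F[t]_{\le D-|I|+1}.$$
This suffices if $|I|=1$. If $|I|\ge2$, then $n-N-j\ge3$ gives
$$D\ge(|I|-1)(n-N-j)-1\ge|I|-1.$$
The products $\prod_{l\in I\setminus i}\tau_l$ span $\mathbb F[t]_{\le|I|-1}$, so summing over $i\in I$ suffices.

*Case 2: no part is big, and some $o_i>0$.* Then $n_i\ge2$, and deleting two vertices of $V_i$ yields exactly the required space.

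*Case 3: all $o_i=0$.* Then every $d_i\ge2j\ge4$. So there are two parts of size at least two, or two singleton parts. In either case the inclusions yield $\mathbb F[t]_{\le1}\,\mathbb F[t]_{\le j+N-2}$, as required. ∎

### Descent

Consider the image of $\mathcal P(a)_{\le r}\otimes W$ under $P\mapsto\bar P$, where $\mathcal P(a)$ is nonzero in degree $r$. Multiplying graded pieces describes this image explicitly. It consists of those $\varphi\in\mathcal L$ such that, for every $i$, each monomial $\lambda^\alpha\mu^\beta\tau_i^\gamma$ in the expansion of $\varphi$ satisfies
$$
\begin{gathered}
0\le\alpha\le r,\qquad0\le\beta\le N_W,\qquad\gamma\le\alpha+\beta,\\
\alpha-\gamma\le a_i,\qquad\beta-\gamma\le b_i,\qquad\alpha+\beta-\gamma\le a_i+b_i.
\end{gathered}\tag{10}
$$

Let $\mathcal V$ be the image of $W\otimes W$, which is the case $a=b$, $r=N_W$. Let $\mathcal V_0\subset\mathcal V$ be the subspace of elements divisible by $\kappa$.

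The maximum of a linear form over the exponent vectors is additive under multiplication in $\mathcal L$. Both $\delta=1+\lambda/\mu$ and $\delta^*$ contain the monomial $1$. Therefore
$$\varphi\in\mathcal V_0\ \Longrightarrow\ \varphi/\delta,\ \varphi/\delta^*\in\mathcal V.\tag{11}$$

**Lemma 8.** *If $\varphi\in\mathcal L$ and $\Pi(\delta\varphi^2)=0$, then $\Pi(\varphi\psi)=0$ for all $\psi\in\mathcal V_0$.*

*Proof.* Define
$$\Lambda(H)=\sum_{z\in\Omega}\Big(\frac{\varphi(z)}{\mathfrak dJ(z)}\Big)^2\,\mathfrak d(\delta H)(z)\qquad(H\in\mathcal L).$$
Since $J$ vanishes to order three at each $z\in\Omega$, we have $\Lambda(J)=\Pi(\delta\varphi^2)=0$.

All exponents in $\mathfrak d(\delta H)$ are even. So every derivation $\partial$ of $\mathbb F$ satisfies $\partial(\Lambda(H))=\Lambda(\partial H)$, where $\partial$ acts on the coefficients of $H$. Thus $\ker\Lambda$ is stable under these derivations.

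Now expand
$$J=\sum_{S\subset V}\Big(\prod_{v\in S}c_v\Big)H_S,\qquad H_S=\kappa^{|S|}\prod_{v\in S}\tau_v\prod_{v\notin S}(\lambda\mu\tau_v^2+c_v^2).$$
Each $\partial/\partial c_v$ kills every $H_S$. By downward induction on $|S|$, all $H_S$ lie in $\ker\Lambda$.

If $|S\cap V_i|$ is odd, then $\partial/\partial s_i$ removes one factor $\tau_i$ from $H_S$. The subproducts of any $l$ of the $\tau_i$ span $\mathbb F[t]_{\le l}$. Hence, for $S$ and $h$ as in (9),
$$\kappa^{2j}\,t\,h(t)^2\prod_{v\notin S}(\lambda\mu\tau_v^2+c_v^2)\in\ker\Lambda.\tag{12}$$

Define an $\mathbb F[t]$-linear map $\iota:\mathbb F[\rho,t]\to\mathcal L$ by
$$\iota(\rho^N)=\lambda^{\lfloor N/2\rfloor}\mu^{\lceil N/2\rceil-1}.$$
Checking both parities of $N$ gives $\partial_\lambda\partial_\mu\big(\delta(\lambda\mu)^N\big)=\iota(\rho^N)^2$. Let $f$ be the polynomial (9) and $H$ the polynomial (12). Then $H=\kappa^{2j}tf^2$ with $\rho^2=\lambda\mu$, so $\mathfrak d(\delta H)=(\kappa^j\iota(f))^2$. Consequently $0=\Lambda(H)=\Pi(\varphi\kappa^j\iota(f))^2$. By linearity,
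$$\Pi\big(\varphi\,\kappa^j\iota(f)\big)=0\qquad\text{for all }f\in U_j(G).\tag{13}$$

It remains to expand $\psi$ in such elements. Fix $M\ge0$. The forms $\kappa^j\iota(\rho^N)$ with $j\ge0$, $N\ge1$ and $j+N-1=M$ have distinct $\kappa$-orders. So they are a basis of the forms of degree $M$ in $\lambda,\mu$. Their degrees in $\lambda$ and $\mu$ are $\lceil(M+j)/2\rceil$ and $\lfloor(M+j)/2\rfloor$. By a dimension count, those with $M+j\le2l$ span the forms of degree $M$ that have degree at most $l$ in each variable.

Write $\psi=\sum\kappa^j\iota(\rho^N)g_{j,N}(t)$ in these bases. Only $j\ge1$ occurs, because $\kappa$ divides $\psi$. If $\tau_i^\gamma$ occurs in $g_{j,N}$, then (10) gives
$$M+j\le2N_W,\qquad\gamma\le M,\qquad M+j\le2(b_i+\gamma),\qquad M-\gamma\le2b_i.$$
Since $2N_W\le n-2$ and $2b_i\le d_i-1$, the hypotheses of Lemma 7 hold. So $\rho^Ng_{j,N}\in U_j(G)$, and (13) finishes the proof. ∎

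**Theorem 9.**

1. *The form $(\varphi,\psi)\mapsto\Pi(\varphi\psi)$ is nondegenerate on $\mathcal V_0$.*
2. *The only null polynomial in $W\otimes W$ is zero.*

*Proof.* (1) Let $\varphi$ be in the radical. Then $\Pi(\varphi\varphi^*)=0$, so $\kappa^2$ divides $\varphi$ by Lemma 6. By (11), $\varphi/\delta\in\mathcal V_0$. Hence
$$\Pi\big(\delta(\varphi/\delta)^2\big)=\Pi(\varphi\cdot\varphi/\delta)=0.$$
By Lemma 8, $\varphi/\delta$ is again in the radical. So $\varphi$ is divisible by every power of $\kappa$, and $\varphi=0$.

(2) Let $P$ be null. The polynomial $P(p,p)\in\mathcal P(d-1)$ vanishes at all nodes, so it is zero. Thus $\bar P\in\mathcal V_0$. Lemma 5 gives $\Pi(\bar P\bar Q)=0$ for all $Q\in W\otimes W$, so $\bar P=0$ by part 1.

Therefore $P=\Delta P'$ with $P'\in W\otimes W$. Now $\Delta$ is nonzero at every point of $T$, and every $\Delta_v$ is a nonzero polynomial. So $P'$ is null, and induction on the degree finishes the proof. ∎

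## 4. The dimension count

Let $n_o$ and $n_e$ be the numbers of vertices in parts of odd and even size. Let $m_o$ be the number of edges with both ends in odd parts, and $m_e$ the number with both ends in even parts. Put
$$h_i=\lfloor n_i/2\rfloor,\qquad\sigma=\tfrac12\big(m+\lfloor\nu/2\rfloor\big).$$

**Lemma 10.**
$$2Z(G)+\sum_vX(d_v)=\begin{cases}\sigma^2/2-\sigma+n_e^2/8,&n\text{ odd},\\ \sigma^2/2+n_o^2/8-(m+m_o)/2,&n\text{ even}.\end{cases}$$

*Proof.* Substitute $X(j)=(j^2-2j+(j\bmod2))/4$ and put $\eta_i=d_i\bmod2$. The left side becomes
$$\frac{m^2}8-\frac m2+\frac14\sum_{i<j}n_in_j\Big\lceil\frac{\nu-\varepsilon_i-\varepsilon_j}2\Big\rceil+\frac18\sum_i\eta_i(n_i^2+\varepsilon_i)+\frac34\binom{\lfloor\nu/2\rfloor}2-\frac18\binom\nu2.$$
For odd $n$ we have $\eta_i=1-\varepsilon_i$, and the last four terms sum to
$$\frac{(\nu-1)m}8+\frac{n_e^2}8+\frac{(\nu-1)(\nu-9)}{32}.$$
For even $n$ we have $\eta_i=\varepsilon_i$, and they sum to
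$$\frac{\nu m}8+\frac{n_o^2}8-\frac{m_o}2+\frac{\nu^2}{32}.$$
These give the stated expressions. ∎

Now set
$$r=\lfloor(n-1)/2\rfloor,\qquad a_i=r-h_i,\qquad A=\mathcal P(a)_{\le r},\qquad B=\mathcal P(d-2-a)_{\le n-3-r}.$$
For odd $n$ we have $a_i=\lfloor d_i/2\rfloor$. For even $n$ we have $a=b$ and $A=W$. In both cases $B\subset W$ and $a_i+b_i\le d_i-1$.

At the two truncation degrees, $\pi$ equals $\lceil\nu/2\rceil$ for $A$ and $k-1-\lceil\nu/2\rceil$ for $B$. Both are nonnegative, so (4) gives
$$\dim A=\binom{r+2}2-\sum_i\binom{h_i+1}2,\qquad\dim B=\binom{n-1-r}2-\sum_i\binom{n_i-h_i}2.$$
From these formulas and the values of $a_v$ we obtain:

| | $n$ odd | $n$ even |
|---|---|---|
| $\dim A+\dim B$ | $\sigma+1$ | $\sigma$ |
| $\dim A-\dim B$ | $n-n_e/2$ | $n_o/2$ |
| $\sum_v(a_v^2-X(d_v))$ | $\sum_{n_i\text{ odd}}n_id_i/2$ | $n_e-(m+m_e-m_o)/2$ |

With Lemma 10, the table gives
$$(\dim A)^2+(\dim B)^2-\sum_va_v^2=2Z(G)+\begin{cases}m+n_o+2\sum_{n_i\text{ odd}}h_i^2,&n\text{ odd},\\ m-n_e+m_e/2,&n\text{ even}.\end{cases}\tag{14}$$

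Let $A\cdot A$ be the span of all products of two elements of $A$. Let $(A\otimes A)_0$ be the space of $Q\in A\otimes A$ with $Q(p,p)\equiv0$. It has dimension $(\dim A)^2-\dim(A\cdot A)$.

Let $Y_v$ be the space of multiples of $x+x'$ that have degree at most $a_v$ in each variable. It has dimension $a_v^2$. Put $\mathcal Y=\mathbb F^T\oplus\bigoplus_vY_v$, and consider two maps:

* $(A\otimes A)_0\to\mathcal Y$, sending $Q$ to $(Q|_T,(Q_v)_v)$;
* $B\otimes B\to\operatorname{Hom}(\mathcal Y,\mathbb F)$, sending $P$ to the functional
$$(g,(g_v)_v)\mapsto\sum_{(e,f)\in T}\omega_e\omega_fP(e,f)g(e,f)+\sum_vL_v(P_vg_v).$$

Call their kernels $\mathcal N_A$ and $\mathcal N_B$. By (5) their images annihilate each other, so their ranks sum to at most $\dim\mathcal Y=|T|+\sum_va_v^2$. By (14), Theorem 1 follows once we prove
$$\dim(A\cdot A)+\dim\mathcal N_A+\dim\mathcal N_B\le\begin{cases}m+n_o+2\sum_{n_i\text{ odd}}h_i^2,&n\text{ odd},\\ m-n_e+m_e/2,&n\text{ even}.\end{cases}\tag{15}$$

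## 5. Proof of (15) for odd $n$

We have $A\cdot A\subset\mathcal P(2a)_{\le n-1}$, and the latter space has dimension $m+n_o$ by (4).

For $P\in\mathcal N_B$, the restriction $P_v$ has degree at most $\lfloor(d_v-3)/2\rfloor\le a_v-1$ in each variable. Lemma 4 gives $P_v=0$. So $P$ is null, and $\mathcal N_B=0$ by Theorem 9.

It remains to show that $\dim\mathcal N_A\le2\sum_{n_i\text{ odd}}h_i^2$. Every $Q\in\mathcal N_A$ is null, and $\kappa$ divides $\bar Q$.

Give the monomial $\lambda^\alpha\mu^\beta\tau_i^\gamma$ the *$i$-weight* $\alpha+\beta-\gamma$. The $i$-weights occurring in $\bar Q$ are at most $2a_i$. This bound equals $d_i-1=2b_i$ for even $n_i$, and $d_i=2b_i+2$ for odd $n_i$.

Fix an odd part $i$. The component of $\bar Q$ of $i$-weight $w$ is determined by its value at $\tau_i=1$. That value is a polynomial in $\lambda,\mu$ whose exponents all lie in $[w-a_i,\ a_i+h_i]$. Since $\kappa$ is homogeneous for the weight, divisibility of $\bar Q$ by a power of $\kappa$ passes to each component.

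**Step 1.** The component of weight $d_i$ has $h_i+1$ possible exponents in each variable and is divisible by $\kappa$. So it ranges over a space of dimension at most $h_i^2$. Require it to vanish for every odd part. This imposes at most $\sum_{n_i\text{ odd}}h_i^2$ linear conditions on $\mathcal N_A$.

Under these conditions, (8) shows that $\theta Q\in\mathcal P(d-1)$. At a node $p_e$, the derivatives of $Q(\cdot,p_e)$ along both lines through $p_e$ vanish, because $Q$ is null. So $\theta Q$ vanishes at all nodes, and $\theta Q=0$ by Lemma 3. Hence $\kappa^2$ divides $\bar Q$.

**Step 2.** The component of weight $d_i-1$ has $h_i+2$ possible exponents in each variable and is now divisible by $\kappa^2$. Requiring it to vanish for every odd part imposes at most $\sum_{n_i\text{ odd}}h_i^2$ further conditions.

**Step 3.** We show that these conditions force $Q=0$. For every $i$, all $i$-weights of $\bar Q$ are now at most $2b_i$. Put $\varphi=\bar Q/(\delta\delta^*)$.

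Division by $\delta$ lowers the maxima of $\alpha$ and $\alpha-\gamma$ by one. Division by $\delta^*$ does the same for $\beta$ and $\beta-\gamma$. Since $r-1=N_W$ and $a_i-1\le b_i$, the description (10) shows that $\varphi\in\mathcal V$. It also shows that $\delta\varphi$ lies in the image of $A\otimes W$.

As $Q$ is null and $a_i+b_i\le d_i-1$, Lemma 5 gives $\Pi(\bar Q\psi)=0$ for all $\psi\in\mathcal V$. Taking $\psi=\varphi^*$ gives $\Pi\big((\delta\varphi)(\delta\varphi)^*\big)=0$. By Lemma 6, $\kappa^2$ divides $\delta\varphi$, so $\varphi\in\mathcal V_0$.

Taking $\psi=\varphi/\delta^*$ now gives $\Pi(\delta\varphi^2)=0$. Lemma 8 and Theorem 9(1) imply $\varphi=0$. Thus $Q=\Delta Q'$, where $Q'\in\mathcal P(a-1)^{\otimes2}\subset W\otimes W$ is null. Theorem 9(2) gives $Q=0$. ∎

## 6. Proof of (15) for even $n$

Here $A=W$, so $\mathcal N_A=0$ by Theorem 9. Call a vertex *even* or *odd* according to the parity of its degree, which is also the parity of the size of its part.

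For even $v$, equip $\mathbb F^{E_v}$ with the bilinear form $\sum_e\omega_eg_eg'_e$. Let $A_v\subset\mathbb F^{E_v}$ consist of the evaluations of polynomials of degree at most $a_v=d_v/2-1$. By (2), $A_v=A_v^\perp$. Both $A$ and $B$ restrict into $A_v$.

Let $\mathcal K$ be the space of tuples $(P,(M_v)_v)$, where $P\in B\otimes B$ and $M_v$ is an $E\times E$ matrix supported on $E_v\times E_v$, such that:

* for odd $v$, $P_v=0$ and $M_v=0$;
* for even $v$, $\sum_{e,f}\omega_e\omega_fM_v(e,f)g_eg'_f=0$ for all $g,g'\in A_v$;
* $R(e,f)P(e,f)=\sum_vM_v(e,f)$ for all $e,f$, including $e=f$.

**Lemma 11.** $\dim(A\cdot A)+\dim\mathcal N_B\le m-n_e+\dim\mathcal K$.

*Proof.* Let $P\in\mathcal N_B$. For odd $v$, Lemma 4 gives $P_v=0$, and we put $M_v=0$.

For even $v$, put $M_v(e,f)=R(e,f)P(e,f)$ for distinct $e,f\in E_v$. The functional $g\mapsto L_v(P_vg)$ on $A_v\otimes A_v$ kills $Y_v$. So it depends only on $g(x,x)$, which is an arbitrary polynomial of degree at most $d_v-2$. The diagonals of $M_v$ that satisfy the second condition therefore form an affine line.

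The resulting tuples form a vector space of dimension $\dim\mathcal N_B+n_e$. They satisfy all three conditions, except that the diagonal defects
$$\chi_e=R(e,e)P(e,e)+\sum_vM_v(e,e)$$
may be nonzero. By (5) and the second condition, $\sum_e\omega_e^2\chi_eQ(e,e)=0$ for all $Q\in A\otimes A$. By Lemma 3, $\chi$ lies in a space of dimension $m-\dim(A\cdot A)$. The tuples with $\chi=0$ lie in $\mathcal K$, which proves the inequality. ∎

It remains to prove $\dim\mathcal K\le m_e/2$. To an element of $\mathcal K$ attach vectors $y_v,z_v\in\mathbb F^{E_v}$, defined by
$$y_{v,e}=\omega_eM_v(e,e),\qquad z_{v,e}=\omega_eP(e,e).$$
We use primes for the data of a second element of $\mathcal K$.

**Lemma 12.**

1. *If $y_v=z_v=0$, then $P_v=0$, and $y_{w,e}=z_{w,e}=0$ for every edge $e=vw$. If this holds for all $v$, the element is zero.*
2. *For each element of $\mathcal K$ there is another with $(y'_v,z'_v)=(z_v,0)$ for all $v$.*
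3. *If $v$ is even and $z_v=z'_v=0$, then $\sum_{e\in E_v}y_{v,e}y'_{v,e}=0$.*

*Proof.* (1) For odd $v$ we have $P_v=0$ by definition. For even $v$, the condition $z_v=0$ gives $P_v=(x+x')g$. The condition $y_v=0$ gives $L_v(P_vh)=0$ for all $h\in A_v\otimes A_v$. So $g=0$ by Lemma 4. The assertion about $e=vw$ follows from $P(e,e)=0$ and the third defining condition. The last assertion follows from Theorem 9(2).

(2) Replace $P$ by $P^*$. For even $v$ and $e,f\in E_v$, replace $M_v(e,f)$ by $M_v(f,e)+P(f,e)$. The new tuple satisfies the second condition because $A_v=A_v^\perp$. It satisfies the third off the diagonal by Lemma 2. On the diagonal, $P(e,e)$ is either zero or added twice. So the new tuple lies in $\mathcal K$, and its data are $(y_v+z_v,z_v)$. Add it to the original element.

(3) Applying part 1 to the sum constructed in part 2 shows that $P_v$ is symmetric. Since $z_v=0$, we get $M_v(e,f)+M_v(f,e)=P(e,f)$ on all of $E_v\times E_v$.

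Define an operator on $\mathbb F^{E_v}$ by $(Mg)_e=\sum_f\omega_fM_v(e,f)g_f$. It preserves $A_v$. It agrees with its adjoint on $A_v$, because the operator defined in the same way by $P_v$ kills $A_v$. The same holds for $M'$.

The action of $MM'$ on $\mathbb F^{E_v}/A_v$ is therefore dual to the action of $M'M$ on $A_v$. Hence
$$\operatorname{tr}(MM')=2\operatorname{tr}(MM'|_{A_v})=0.$$
On the other hand, $R(e,f)R(f,e)=0$ for distinct $e,f\in E_v$. So only diagonal entries contribute to the trace, and it equals $\sum_ey_{v,e}y'_{v,e}$. ∎

The directional degree bounds of $B$ are
$$b'_i=d_i-2-a_i=n/2-1-\lceil n_i/2\rceil,$$
and its total degree bound is $n/2-2$.

**Lemma 13.** *Suppose a function $E\to\mathbb F$ is given on each $E_v$ by a polynomial in $x_e$ of degree at most $b'_v$. Then it is the evaluation of an element of $B$.*

*Proof.* Let $g\in\mathcal P(d-1)$ be its interpolant, of total degree $N\le n-2$. On each $C_v$, the polynomial $g$ has degree at most $b'_v$.

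Write $g=\sum_jx^jg_j(\xi_i)$. For $j>b'_i$, the polynomial $g_j$ has $n_i$ roots and degree at most $N-j$. Hence
$$\deg_ig\le\max(b'_i,\ N-n_i).$$
So the top form of $g$ is divisible by $\prod_i\xi_i^{\min(n_i,\,N-b'_i)}$.

Suppose $N\ge n/2-1$. Then each exponent is at least $n_i/2$. If one of them equals $N-b'_i$, their sum is at least $N+1$. Otherwise their sum is $n>N$. Both are impossible.

Thus $N\le n/2-2$. Then $N-n_i\le b'_i$ for all $i$, so $g\in B$. ∎

**Lemma 14.** *For any two elements of $\mathcal K$ and any even part $V_i$,*
$$\sum_{v\in V_i}\sum_{e\in E_v}x_e\big(y_{v,e}z'_{v,e}+y'_{v,e}z_{v,e}\big)=0.$$

*Proof.* For $h\in B$ and $v\in e$, put
$$(\tilde Ph)(e)=\sum_f\omega_f\big(R_1(v,f)P(e,f)+M_v(e,f)\big)h(p_f).$$
This does not depend on the choice of the end $v$. Indeed, by the third defining condition, the two choices differ by
$$\sum_wR_2(e,w)\sum_{f\in E_w}\omega_fP(e,f)h(p_f).$$
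This is zero by (2), since $B\cdot B\subset\mathcal P(d-2)$.

On $E_v$, the function $\tilde Ph$ is a polynomial in $x_e$ of degree at most $b'_v$. For the first summand this holds because $P\in B\otimes B$. For the second, either $M_v=0$, or $v$ is even and the operator of $M_v$ preserves $A_v$. By Lemma 13, $\tilde Ph$ is the evaluation of an element of $B$.

Expanding $P$ and $P'$ into simple tensors, we conclude that
$$e\longmapsto\big(\tilde P[P'(p_e,\cdot)]\big)(e)+\big(\tilde P'[P(p_e,\cdot)]\big)(e)$$
is the evaluation of some $g\in B\cdot B$. Compute both terms with the same end $v$ of $e$. The terms containing $R_1$ cancel, and so do the off-diagonal terms of $M_v$ and $M'_v$. What remains is
$$\omega_eg(p_e)=y_{v,e}z'_{v,e}+y'_{v,e}z_{v,e}.$$

Now $\deg_ig\le d_i-2$ and $\deg g\le n-4$. So the coefficient $g_0(\xi_i)$ of $x^{d_i-2}$ in $g$ has degree at most $n_i-2$. By (2), the sum in the lemma equals $\sum_{v\in V_i}\zeta_vg_0(c_v)$. This is zero by Lagrange interpolation at the $n_i$ points $c_v$. ∎

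**Lemma 15.** $\dim\mathcal K\le m_e/2$.

*Proof.* Number the even parts $V_1,\dots,V_l$. Let $\mathcal K_i$ consist of the elements with $y_v=z_v=0$ for all $v\in V_1\cup\dots\cup V_i$. Then $\mathcal K_0=\mathcal K$, and $\mathcal K_l=0$ by Lemma 12(1).

Fix $i$. The quotient $\mathcal K_{i-1}/\mathcal K_i$ is isomorphic to the space $U$ of data $(y,z)=(y_v,z_v)_{v\in V_i}$ of elements of $\mathcal K_{i-1}$. By Lemma 12(1), each such $y_v$ and $z_v$ is supported on the edges to $V_{i+1}\cup\dots\cup V_l$.

Let $U^y=\{y:(y,0)\in U\}$, and let $U^z$ be the projection of $U$ to the $z$-coordinates. Then $\dim U=\dim U^y+\dim U^z$. By Lemma 12(2), $U^z\subset U^y$.

Let $S_v$ be the projection of $U^y$ to $\mathbb F^{E_v}$. By Lemma 12(3), $S_v$ is self-orthogonal for the standard dot product. Hence
$$\dim S_v\le\tfrac12(n_{i+1}+\dots+n_l).$$

By (3), the form $\sum_ex_ey_ey'_e$ is nondegenerate on each $S_v$. So the sum of these forms is nondegenerate on $\bigoplus_{v\in V_i}S_v$. This space contains $U^y$ and $U^z$, and they are orthogonal to each other by Lemma 14. Therefore
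$$\dim U\le\sum_{v\in V_i}\dim S_v\le\tfrac12\,n_i(n_{i+1}+\dots+n_l).$$
Summing over $i$ proves the lemma. ∎

Lemmas 11 and 15 give (15) for even $n$. Thus every drawing of $G$ satisfies $|T|\ge2Z(G)$. Together with Harborth's upper bound,
$$Z(G)\le\operatorname{iocr}(G)\le\operatorname{cr}(G)\le Z(G),$$
and Theorem 1 is proved. ∎
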